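# Breaking Stretch 2 for All-Pairs Shortest Paths in Quadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how accurately All-Pairs Shortest Paths (APSP) in undirected graphs can be approximated in $\tilde O(n^2)$ time. The best stretch known in this time has been $2$, even with a constant additive error. We lower it to $5/3+\epsilon$.

For every fixed $\epsilon>0$, we give a deterministic $\tilde O(n^2)$-time algorithm whose estimate for each pair is at most $(5/3+\epsilon)\,d(u,v)+\beta W_{u,v}$. Here $\beta$ is a constant and $W_{u,v}$ is the largest edge weight on a shortest $u$–$v$ path. On weighted graphs with $O(n^{1.04})$ edges, we obtain stretch $5/3+\epsilon$ in the same time with no additive term.

Both algorithms use rectangular matrix multiplication, and we give evidence that they must. Under the combinatorial clique hypothesis, no combinatorial algorithm achieves stretch $2-\epsilon$ with constant additive error in $n^{2+o(1)}$ time, even on sparse unweighted graphs.

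## 1 Introduction

APSP asks for the distance $d(u,v)$ between every two vertices of a graph with $n$ vertices and $m$ edges. Writing the answer takes $n^2$ time, and a central aim of work on approximate APSP is to learn how much accuracy is possible in essentially this time.

All graphs in this paper are undirected. Estimates $\delta$ form an *$(s,b)$-approximation* if $d(u,v)\le\delta(u,v)\le s\cdot d(u,v)+b$ for all pairs. We call $s$ the *stretch*, and speak of an $s$-approximation when $b=0$. In weighted graphs we measure $b$ in units of $W_{u,v}$, the largest edge weight on a shortest $u$–$v$ path. Following informal usage, an algorithm is *combinatorial* if it avoids fast matrix multiplication and related algebraic techniques.

**The barrier at 2.** Dor, Halperin, and Zwick [DHZ00] observed that telling distance $2$ from distance $4$ suffices to multiply Boolean matrices. This made $2$ the target stretch for fast algorithms. Dory, Forster, Kirkpatrick, Nazari, Vassilevska Williams, and de Vos [DFK+24] reached stretch $2$ in $O(n^{2.032})$ time for unweighted graphs, and stretch $2+\epsilon$ in $O(n^{2.214})$ time for weighted graphs. They asked whether quadratic time is attainable, and whether combinatorial algorithms are inherently slower.

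**Distant pairs and sparse graphs.** The reduction of [DHZ00] concerns pairs at distance $2$ in dense graphs. It leaves room for a smaller stretch if we allow an additive error, or if the graph is sparse. Yet the known quadratic-time algorithms stop at $2$ in these settings too (Table 1).

Baswana and Kavitha [BK10] compute a $(2,W_{u,v})$-approximation, and a $2$-approximation when $m\le n^{3/2}$. For unweighted graphs, stretch $2$ was obtained for pairs at distance $\Omega(\log n)$ [DHZ00], then $\Omega(\log\log n)$ [Gup25], and recently for all pairs beyond a constant distance [GS26]. Near-additive algorithms [Elk05, EGN22] have stretch $1+\epsilon$, but for each fixed additive term their exponent is strictly above $2$.

**Question 1.** *Can stretch below $2$ be achieved in $\tilde O(n^2)$ time with constant additive error? Can it be achieved with no additive error on graphs with $n^{1+c}$ edges, for some $c>0$?*

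| Reference | Graphs | Guarantee in $\tilde O(n^2)$ time |
|---|---|---|
| [DHZ00] | unweighted | $(1,O(\log n))$ |
| [Gup25] | unweighted | $2$, if $d(u,v)=\Omega(\log\log n)$ |
| [GS26] | unweighted | $2$, if $d(u,v)$ exceeds a constant |
| [CZ01] | weighted | $3$ |
| [BK10] | weighted | $(2,W_{u,v})$ |
| [BK10] | weighted, $m\le n^{3/2}$ | $2$ |
| **This work** | weighted | $(5/3+\epsilon,\ O(W_{u,v}))$ |
| **This work** | weighted, $m\le n^{1.04}$ | $5/3+\epsilon$ |

*Table 1: Approximate APSP in quadratic time.*

### 1.1 Our Results

We answer both parts of Question 1 positively. Throughout, $\epsilon\in(0,1/2)$ is fixed and weights are positive integers bounded by $n^{O(1)}$. We write $\mathrm{MM}(\lambda)$ for the time to multiply an $n\times\lambda$ Boolean matrix by a $\lambda\times n$ one.

**Graphs of any density.** Our main result is the following.

**Theorem 1.1.** *There is a constant $\beta=(1/\epsilon)^{O(1)}$ and a deterministic algorithm that computes $(5/3+\epsilon,\beta W_{u,v})$-approximate APSP in weighted graphs in $\tilde O(n^2)$ time.*

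In unweighted graphs, this gives stretch $5/3+2\epsilon$ for all pairs at distance at least $\beta/\epsilon$. It thus improves the stretch in [GS26] and removes the randomness. To our knowledge, it is the first quadratic-time algorithm with stretch below $2$ and constant additive error.

**Sparse graphs.** Theorem 1.1 rests on a purely multiplicative result.

**Theorem 1.2.** *For every fixed $r\in[0,3/4]$, there is a deterministic algorithm that computes $(5/3+\epsilon)$-approximate APSP in weighted graphs in time*
$$\tilde O\big(m^{4/3}n^{(2-r)/3}+\mathrm{MM}(n^r)\big).$$
*In particular, it runs in $\tilde O(n^2)$ time when $m=O(n^{1.04})$.*

The quadratic bounds in both theorems need only Coppersmith's 1982 algorithm. Newer matrix multiplication bounds widen the range (Table 2).

| $m$ | $r$ | This work | Dijkstra | Bound used |
|---|---|---|---|---|
| $n^{1.04}$ | $0.17$ | $\tilde O(n^2)$ | $n^{2.04}$ | [Cop82] |
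| $n^{1.08}$ | $0.321$ | $n^{2+o(1)}$ | $n^{2.08}$ | [VXXZ24] |
| $n^{1.116}$ | $0.465$ | $n^{2+o(1)}$ | $n^{2.116}$ | [OAI26] |
| $n^{1.246}$ | $0.709$ | $\tilde O(n^{2.092})$ | $n^{2.246}$ | [OAI26] |

*Table 2: Stretch $5/3+\epsilon$ in sparse weighted graphs. The last two rows rely on a preprint.*

**Smaller stretch.** Let $\alpha$ be the dual exponent of matrix multiplication, so that $\mathrm{MM}(n^r)=n^{2+o(1)}$ for $r<\alpha$. Our stretch decreases as $\alpha$ grows.

**Theorem 1.3.** *Let $j\ge1$ be an integer with $\alpha>1-1/j$, and let $s=1+\frac{2}{j+2}+\epsilon$. There are constants $c,\beta>0$ such that, in $n^{2+o(1)}$ time, one can compute $s$-approximate APSP if $m=O(n^{1+c})$, and $(s,\beta W_{u,v})$-approximate APSP for any $m$.*

The bounds cited here give $j=1$. A bound $\alpha>1/2$ would give stretch $3/2+\epsilon$.

**Combinatorial algorithms.** The *combinatorial clique hypothesis* (see [DJVW22]) asserts that for no fixed $q\ge3$ and $\gamma>0$ does a combinatorial algorithm detect a $q$-clique in an $N$-vertex graph in $O(N^{q-\gamma})$ time.

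**Theorem 1.4.** *Assume the combinatorial clique hypothesis. For all constants $\epsilon,\beta,c>0$ there is $\gamma>0$ such that no combinatorial algorithm computes $(2-\epsilon,\beta)$-approximate APSP in $O(n^{2+\gamma})$ time on unweighted graphs with $O(n^{1+c})$ edges.*

The $(2,1)$-approximation of [BK10] is combinatorial. So, under the hypothesis, $2$ is exactly the best stretch for combinatorial algorithms with quadratic time and constant additive error. Theorem 1.1 then separates them from general algorithms.

### 1.2 Technical Overview

**Why pivots stop at 2.** Suppose the graph is sparse. We can afford Dijkstra's algorithm from a set $S$ of $n^{1-\rho}$ pivots, for a small constant $\rho$. Each vertex has a *small ball*, of size about $n^\rho$, that reaches out to its nearest pivot.

Take a shortest $u$–$v$ path of length $d$. Remove its parts in the small balls of $u$ and $v$, and let $\mu$ be the length of the middle segment that remains. One of the two balls has radius at most $(d-\mu)/2$, so routing through its pivot has error at most $d-\mu$. The stretch approaches $2$ only when the middle segment is short.

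**Short middle segments.** We give each vertex a second, *large ball*, of size about $n^{1-r}$. These balls are hit by a set $L$ of only $\tilde O(n^r)$ landmarks. Routing all pairs through their best landmark is a thin matrix product, which takes $\tilde O(n^2)$ time for $r=0.17$.

Now consider the large ball around the start of the middle segment.

- If the segment leaves this ball, a landmark lies within distance $\mu$ of the path, and the error is at most $2\mu$.
- If the segment stays inside, the path consists of a small ball, a large ball, and a small ball. There are about $n^{1-r+O(\rho)}$ such combinations per source. This is less than $n$ for small $\rho$, so we can list them all and get exact distances.

The error is therefore at most $\min\{d-\mu,2\mu\}\le2d/3$.

One difficulty remains: a vertex may lie in the small balls of very many vertices, which would inflate the listing. We therefore size the large balls by the listing work they cause, and not by their number of vertices.

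**Dense graphs.** Paths that use an edge far down the sorted adjacency lists of its endpoints are handled by further thin products. The other paths lie in a graph with $O(n^{2-r})$ edges. We replace that graph by a near-additive emulator sparse enough for Theorem 1.2.

**The lower bound.** In the reduction of [DHZ00], one backward step destroys the test. We nest $k$ tests for the same clique problem along a path of length $2k$. Each test guesses again the part of the clique that the outer tests would have forgotten. A false path must take a backward step in every test, which doubles its length.

### 1.3 Additional Related Work

**Distance oracles below stretch 2.** The closest earlier idea is due to Agarwal and Godfrey [AG13] and Agarwal [Aga14]. They cover a shortest path by a chain of balls and use the pivot of the smallest one, which gives stretch $5/3$, $3/2$, and so on. Their queries search these balls, at polynomial cost per pair. We make the inner balls almost linear in size, so that their pivots fit into one thin product, and we list the chains once for all pairs.

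**Other ingredients.** Balls and pivots come from Thorup and Zwick [TZ05], and balls measured by edges appear in [PR14]. Lemma 4.1 is a weighted version of the treatment of dense paths in [DFK+24], using lightest edges as in [CZ01]. Lemma 4.2 is a variant of the emulators of [TZ06, EGN22]; we include a proof to have a deterministic version. Clique reductions with tuples as vertices appear in [LVW18, DJVW22], and the doubling in Section 5 resembles the hierarchy of [ABP18]. For purely additive approximations, see [SY24, JKSV25].

### 1.4 Discussion

We do not prove that $5/3$ is optimal, but there is a concrete obstacle at that value. Three Boolean matrices define a four-layer graph, in which an entry of their product is $1$ if the corresponding distance is $3$, and $0$ if it is at least $5$. Improving Theorem 1.2 below $5/3$ therefore means multiplying three matrices with $n^{1+c}$ ones each in almost quadratic time. We know how to do this only if $\alpha>1/2$.

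Our constant $\beta$ is large, and we have not optimized it. Theorem 1.1 gives no improvement for pairs whose distance is dominated by a few edges. In particular, it does not give a quadratic-time $2$-approximation for dense weighted graphs.

## 2 Preliminaries

We take $m\ge n$ in all bounds. For a set $S$, let $d(u,S)=\min_{x\in S}d(u,x)$, with $d(u,\emptyset)=\infty$. For a path $\pi$, let $\pi[x,y]$ be its subpath from $x$ to $y$. For a cost function $c$, let $c(A)=\sum_{x\in A}c(x)$. Every estimate we compute is at least the length of some walk between its endpoints, so we only prove upper bounds on estimates.

**Rectangular matrix multiplication.** We use the following theorem.

**Theorem 2.1** ([Cop82]). *Deterministically, $\mathrm{MM}(n^{0.17})=\tilde O(n^2)$.*

Table 2 also uses $\alpha>0.321$ [VXXZ24], and the bounds $\alpha>0.465$ and $\mathrm{MM}(n^{0.709})=O(n^{2.092})$ of [OAI26]. The next lemma is a simple form of Zwick's approximate distance product [Zwi02].

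**Lemma 2.2.** *Let $Z$ be a set of size $\tilde O(\lambda)$, and let values $D(z,v)\in\{0,\dots,n^{O(1)}\}\cup\{\infty\}$ be given for $z\in Z$, $v\in V$. In $\tilde O(\mathrm{MM}(\lambda))$ time we can $(1+\epsilon)$-approximate $\min_{z\in Z}\{D(z,u)+D(z,v)\}$ from above for all $u,v$.*

*Proof.* Round each positive finite value up to a power of $1+\epsilon$, leaving $O(\log n)$ distinct values. For each pair of values, a Boolean product finds the pairs $(u,v)$ for which some $z$ attains them. Split $Z$ into polylogarithmically many blocks of size $\lambda$ to compute these products. ∎

**Hitting sets.** We use the greedy algorithm of [ACIM99] with costs.

**Lemma 2.3.** *Let $c$ be a positive cost function on a set $X$, and let $\sigma\ge1$. Given at most $n$ sets $A_i\subseteq X$ with $c(A_i)\ge c(X)/\sigma$, we can find a set of size $O(\sigma\log n)$ that meets all of them in $\tilde O(\sum_i|A_i|)$ time.*

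*Proof.* For any subfamily, an element drawn with probability proportional to its cost meets at least a $1/\sigma$ fraction of the sets in expectation. So repeatedly taking the element that meets the most remaining sets finishes in $O(\sigma\log n)$ rounds. A priority queue maintains the counts. ∎

## 3 Approximate APSP for Sparse Graphs

Theorem 1.2 and the sparse case of Theorem 1.3 follow from one parameterized algorithm.

**Theorem 3.1.** *Fix an integer $j\ge1$. For any $\sigma,\lambda\in[1,n]$, there is a deterministic algorithm that computes APSP with stretch $(1+\epsilon)\big(1+\frac2{j+2}\big)$ in time*
$$\tilde O\left((\sigma+\lambda)m+\frac{(nm/\sigma)^{j+1}}{\lambda^{j}}+\mathrm{MM}(\lambda)\right).$$

### 3.1 Balls and Portals

**Lemma 3.2.** *Let $c(x)\ge\deg(x)+1$ for all $x\in V$, let $\sigma\in[1,n]$, and put $\tau=c(V)/\sigma$. In $\tilde O(n\tau+m)$ time, a deterministic procedure* Balls$(c,\sigma)$ *computes a set $S$ of size $O(\sigma\log n)$. For each $u$ it also computes a ball $B(u)$, a set of portals $P(u)\supseteq B(u)\cup\{u\}$, and labels $\ell(u,x)\ge d(u,x)$ for $x\in P(u)$, such that:*

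1. *$c(B(u))<\tau$ and $|P(u)|\le2\tau$.*
2. *If $x\notin B(u)$, then $d(u,S)\le d(u,x)$.*
3. *Let $x$ lie on a shortest path that starts at $u$, and suppose all vertices before $x$ lie in $B(u)$. Then $x\in P(u)$ and $\ell(u,x)=d(u,x)$.*

*Proof.* Run Dijkstra's algorithm from $u$, starting with $B(u)=\emptyset$. When a vertex $x$ is extracted and $c(B(u))+c(x)<\tau$, add $x$ to $B(u)$ and scan its edges. Otherwise set $z_u=x$ and stop. Since $c(x)>\deg(x)$, this takes $\tilde O(\tau)$ time.

Let $P(u)$ consist of $u$, the ball, and all neighbors of the ball. Let $\ell(u,\cdot)$ be the tentative distances when the search ends. Property 3 is the usual invariant of Dijkstra's algorithm. Property 1 holds because $|P(u)|\le1+c(B(u))$ and $\tau\ge1$.

Apply Lemma 2.3 to the sets $B(u)\cup\{z_u\}$ for which $z_u$ is defined, and call the result $S$. For such a vertex $u$, every $x\notin B(u)$ satisfies $d(u,x)\ge d(u,z_u)\ge d(u,S)$. If $z_u$ is undefined, then $B(u)$ is the whole component of $u$ and Property 2 is trivial. ∎

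### 3.2 Proof of Theorem 3.1

**Algorithm.**

1. Let $c_1(x)=\deg(x)+1$. Run Balls$(c_1,\sigma)$ to obtain $S,B_1,P_1,\ell_1$.
2. Let $I(x)=\{u:x\in P_1(u)\}$ and $c_2(x)=|I(x)|+\deg(x)+1$. Run Balls$(c_2,\lambda)$ to obtain $L,B_2,P_2,\ell_2$.
3. Run Dijkstra's algorithm from every vertex of $S\cup L$. Let $p(u)$ be a vertex of $S$ nearest to $u$, and set
$$\delta_1(u,v)=\min\{d(u,p(u))+d(p(u),v),\ \ d(v,p(v))+d(p(v),u)\}.$$
4. Using Lemma 2.2, compute a $(1+\epsilon)$-approximation $\delta_2(u,v)$ of $\min_{z\in L}\{d(u,z)+d(z,v)\}$.
5. List all sequences $u,a_0,\dots,a_{j-1},b,v$ with
$$a_0\in P_1(u),\qquad a_{i+1}\in P_2(a_i)\ \ (0\le i<j-1),\qquad b\in B_2(a_{j-1}),\qquad v\in I(b).$$
Let $\delta_3(u,v)$ be the minimum, over the sequences from $u$ to $v$, of
$$\ell_1(u,a_0)+\sum_{i=0}^{j-2}\ell_2(a_i,a_{i+1})+\ell_2(a_{j-1},b)+\ell_1(v,b).$$
6. Return $\delta=\min\{\delta_1,\delta_2,\delta_3\}$. Undefined estimates count as $\infty$.

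**Correctness.** Let $\pi$ be a shortest $u$–$v$ path, of length $d$. We first choose its middle segment.

Let $a$ be the first vertex of $\pi$ outside $B_1(u)$, or $v$ if there is none. Let $b'$ be the last vertex of $\pi$ outside $B_1(v)$, or $u$ if there is none. Put $b=b'$ if $a$ strictly precedes $b'$, and $b=a$ otherwise. In both cases $b$ does not precede $b'$, so Property 3 gives
$$a\in P_1(u),\quad \ell_1(u,a)=d(u,a),\qquad b\in P_1(v),\quad\ell_1(v,b)=d(b,v).$$

Let $\mu=d(a,b)$. If $\mu>0$, then $a\ne v$ and $b=b'\ne u$, so $a\notin B_1(u)$ and $b\notin B_1(v)$. Property 2 gives $d(u,S)+d(v,S)\le d(u,a)+d(b,v)=d-\mu$. By the triangle inequality,
$$\delta_1(u,v)\le d+2\min\{d(u,S),d(v,S)\}\le2d-\mu\qquad\text{if }\mu>0.\tag{1}$$

Next we cover $\pi[a,b]$ by large balls. Put $a_0=a$, and for $i=0,\dots,j-1$ do the following. If $\pi[a_i,b]\subseteq B_2(a_i)$, stop. Otherwise let $a_{i+1}$ be the first vertex of $\pi[a_i,b]$ outside $B_2(a_i)$, which may be $a_i$ itself. By Property 3, $a_{i+1}\in P_2(a_i)$ and its label is exact.

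*Case 1: the process stops at some $i\le j-1$.* Then $b\in B_2(a_i)$, with an exact label. Set $a_{i+1}=\dots=a_{j-1}=a_i$, which is allowed since $a_i\in P_2(a_i)$ with label $0$. Step 5 lists the resulting sequence. Its vertices occur in order on $\pi$ and all its labels are exact, so $\delta_3(u,v)=d$.

*Case 2: the process defines $a_0,\dots,a_j$.* These vertices occur in order on $\pi[a,b]$, so $d(a_i,a_{i+1})\le\mu/j$ for some $i$. Since $a_{i+1}\notin B_2(a_i)$, Property 2 gives $d(a_i,L)\le\mu/j$. Hence
$$\delta_2(u,v)\le(1+\epsilon)(d+2\mu/j).\tag{2}$$
If $\mu\le\frac{j}{j+2}d$, use (2). Otherwise use (1). Either way, $\delta(u,v)\le(1+\epsilon)\big(1+\frac2{j+2}\big)d$.

**Running time.** Let $\tau_1=c_1(V)/\sigma=O(m/\sigma)$, let $C=c_2(V)$, and let $\tau_2=C/\lambda$. By Property 1,
$$n\le C=\sum_u|P_1(u)|+2m+n=O(nm/\sigma).$$
Steps 1 and 2 take $\tilde O(nm/\sigma+n\tau_2)$ time. Step 3 takes $\tilde O((\sigma+\lambda)m+n^2)$ time, and Step 4 takes $\tilde O(\mathrm{MM}(\lambda))$ time.

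In Step 5 there are at most $C$ choices of $(u,a_0)$, and at most $2\tau_2$ choices of each later $a_i$. Given $a_{j-1}$, the work to list the pairs $(b,v)$ is at most
$$\sum_{b\in B_2(a_{j-1})}\big(1+|I(b)|\big)\le c_2(B_2(a_{j-1}))<\tau_2.$$
So Step 5 takes $O(n^2+C\tau_2^j)$ time. Since $C\tau_2^j=O((nm/\sigma)^{j+1}/\lambda^j)$, and this bound also covers Steps 1 and 2, the theorem follows. ∎

### 3.3 Choosing the Parameters

*Proof of Theorem 1.2.* If $m>n^{1+r}$, the claimed bound exceeds $mn$, and we run Dijkstra's algorithm from every vertex. Otherwise apply Theorem 3.1, with $\epsilon$ rescaled, to
$$j=1,\qquad\lambda=n^r,\qquad\sigma=(n^{2-r}m)^{1/3}\le n.$$
Both $\sigma m$ and $(nm/\sigma)^2/\lambda$ equal $m^{4/3}n^{(2-r)/3}$. Also $\lambda\le\sigma$, because $m\ge n$ and $r\le3/4$.

For $r=0.17$ and $m=O(n^{1.04})$, the first term is $O(n^{1.997})$, and Theorem 2.1 bounds the second. ∎

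*Proof of Theorem 1.3 for sparse graphs.* Fix $r$ with $1-1/j<r<\alpha$. Choose $c>0$ with $c\le\min\{r,1-r\}$ and $2c(j+1)\le1-j(1-r)$. Apply Theorem 3.1 with $\sigma=n^{1-c}$ and $\lambda=n^r$. For $m=O(n^{1+c})$ we get $(\sigma+\lambda)m=O(n^2)$. The middle term has exponent $(1+2c)(j+1)-rj\le2$, and $\mathrm{MM}(n^r)=n^{2+o(1)}$. ∎

## 4 Approximate APSP for Graphs of Any Density

We reduce general graphs to sparse ones in two steps. For each pair $u,v$, fix a shortest path $\pi$ whose largest edge weight is $W=W_{u,v}$.

### 4.1 Paths Outside a Sparse Subgraph

**Lemma 4.1.** *Fix $r\in(0,1)$. In $\tilde O(\mathrm{MM}(n^r))$ time we can deterministically compute a subgraph $G'$ with $O(n^{2-r})$ edges and estimates $\delta_0$ such that, for each pair, either $\pi\subseteq G'$ or $\delta_0(u,v)\le(1+\epsilon)(d(u,v)+2W)$.*

*Proof.* Sort each adjacency list by weight. Let $G_i$ contain the first $2^i$ edges of every list. Put $i_0=\lceil(1-r)\log_2n\rceil$ and $G'=G_{i_0}$.

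For each $i\ge i_0$ with $2^i<n$, do the following. Use Lemma 2.3 with unit costs to find a set $Z_i$ that contains one of the first $2^i$ neighbors of every vertex of degree at least $2^i$. Its size is $O((n/2^i)\log n)=\tilde O(n^r)$. Run Dijkstra's algorithm from each $z\in Z_i$ in $G_{i+1}$, which has $O(n2^i)$ edges. This takes $\tilde O(n^2)$ time. Apply Lemma 2.2 to the resulting distances. Finally, let $\delta_0$ be the minimum of the estimates over all $i$.

Suppose $\pi\not\subseteq G'$. Take the largest $i$ with $\pi\not\subseteq G_i$, so that $i\ge i_0$ and $\pi\subseteq G_{i+1}$. Let $x$ be an endpoint of an edge of $\pi$ missing from $G_i$. Then $x$ has more than $2^i$ edges, and its first $2^i$ edges have weight at most $W$. One of them leads to a vertex $z\in Z_i$. The walk that follows $\pi$ with a detour from $x$ to $z$ and back lies in $G_{i+1}$, and has length at most $d(u,v)+2W$. ∎

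### 4.2 A Deterministic Emulator

**Lemma 4.2.** *Fix $c\in(0,1)$. Given a weighted graph with $m$ edges, in $\tilde O(mn^c)$ time we can deterministically compute a weighted graph $H$ on the same vertices, with $O(n^{1+c})$ edges, such that*
$$d(u,v)\le d_H(u,v)\le(1+\epsilon)d(u,v)+\beta_0W$$
*for all pairs, where $\beta_0=O(1/(c\epsilon))^{O(1/c)}$.*

*Proof.* **Construction.** Let $t=\lceil n^c\rceil$ and $S_0=V$. Given $S_i$, compute for each $x\in V$ the list $\Lambda_i(x)$ of its $t$ nearest vertices in $S_i$, or of all reachable ones if there are fewer. This takes $\tilde O(mt)$ time, by a multi-source Dijkstra search in which each vertex accepts at most $t$ sources, with ties broken by source index [RTZ05].

Use Lemma 2.3 to choose $S_{i+1}\subseteq S_i$ meeting every list of size $t$. Then $|S_{i+1}|=O(|S_i|\log n/t)$, and $S_{i+1}=\emptyset$ once $|S_i|<t$. Thus $S_{k+1}=\emptyset$ for some $k=O(1/c)$.

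For every $x$, every $i\le k$, and every $z\in\Lambda_i(x)\setminus\{x\}$, add to $H$ an edge $\{x,z\}$ of weight $d(x,z)$. The size bound, the time bound, and $d_H\ge d$ are immediate. The construction also guarantees that
$$z\in S_i\ \text{ and }\ d(x,z)<d(x,S_{i+1})\quad\Longrightarrow\quad z\in\Lambda_i(x).\tag{3}$$

**Stretch.** Put $g=\max\{4,4k/\epsilon\}$, $R_{-1}=0$, and $R_i=4Wg^i$ for $i\ge0$. Then
$$R_{i-1}+2W\le R_i/2.\tag{4}$$
Define the *level* of $x$ as the least $i\ge0$ with $d(x,S_{i+1})>R_i$. It is at most $k$, and by minimality $d(x,S_i)\le R_{i-1}$.

We traverse $\pi$ by jumps. Suppose we are at $x\ne v$, of level $i$. Let $y$ be the last vertex of $\pi[x,v]$ with
$$d(x,y)\le R_i/2\qquad\text{and}\qquad d(y,S_i)\le R_{i-1}.$$
It exists because $x$ qualifies. Let $z$ be a vertex of $S_i$ nearest to $y$. Let $x'$ be the successor of $y$ on $\pi$, or $v$ if $y=v$. By (4) and the triangle inequality,
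$$d(x,z)\le R_i/2+R_{i-1}\le R_i<d(x,S_{i+1}),$$
$$d(x',z)\le W+R_{i-1}\le R_i/2-W<d(x',S_{i+1}).$$
The last inequality uses $d(x,x')\le R_i/2+W$. By (3), $z$ belongs to both $\Lambda_i(x)$ and $\Lambda_i(x')$. So $d_H(x,x')\le d(x,x')+2R_{i-1}$, and we continue from $x'$.

Any later jump of level $i$ starts after $y$, at a vertex within distance $R_{i-1}$ of $S_i$. By the choice of $y$, that vertex is more than $R_i/2$ beyond $x$. There are therefore at most $1+2d(u,v)/R_i$ jumps of level $i$. Jumps of level $0$ have no error, so the total error is at most
$$\sum_{i=1}^k2R_{i-1}\Big(1+\frac{2d(u,v)}{R_i}\Big)\le11g^{k-1}W+\frac{4k}{g}\,d(u,v).$$
Since $4k/g\le\epsilon$, this proves the lemma. ∎

### 4.3 Combining the Steps

*Proof of Theorem 1.1.* Apply Lemma 4.1 with $r=0.17$. Apply Lemma 4.2 to $G'$ with $c=0.04$, and apply Theorem 1.2 to the resulting graph $H$. Return the minimum of this estimate and $\delta_0$. The three steps take $\tilde O(n^2)$, $\tilde O(n^{2-r+c})$, and $\tilde O(n^2)$ time.

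If $\pi\not\subseteq G'$, the estimate is at most $(1+\epsilon)(d(u,v)+2W)$. Otherwise $\pi$ is also a shortest path in $G'$, and the estimate is at most
$$(5/3+\epsilon)\big((1+\epsilon)d(u,v)+\beta_0W\big).$$
Rescaling $\epsilon$ completes the proof. ∎

The dense case of Theorem 1.3 follows in the same way, using the values of $r$ and $c$ chosen for it in Section 3.3. They satisfy $c\le r$, so building the emulator takes $\tilde O(n^2)$ time.

## 5 A Lower Bound for Combinatorial Algorithms

Theorem 1.4 follows from an unconditional reduction. We say that a list of vertices *forms a clique* if its entries are distinct and pairwise adjacent.

**Theorem 5.1.** *Fix integers $k\ge1$ and $t\ge2^k-1$. Given an $N$-vertex graph $F$, in $O(N^{2t})$ time we can construct an unweighted graph $G$ with $\Theta(N^t)$ vertices and $O(N^{t+2^{k-1}})$ edges, and a set $Q$ of vertex pairs, such that:*

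1. *If $F$ has a $(2t+1)$-clique, some pair in $Q$ is at distance at most $2k$.*
2. *Otherwise, every pair in $Q$ is at distance at least $4k$.*

*Proof.* **Construction.** Let $X=V(F)$ and $h_i=2^i-1$. The graph $G$ has $2k+1$ layers, in the order
$$A_0,\dots,A_{k-1},\ C,\ A'_{k-1},\dots,A'_0.$$
Each $A_i$ and $A_i'$ is a copy of $X^t$, and $C=X^{h_k}$.

For $1\le i\le k$, take any $w\in X^{h_i}$ and $y\in X^{t-h_{i-1}}$ whose entries together form a clique in $F$. Add a *left edge of level $i$* from
$$x=(w_1,\dots,w_{h_{i-1}},\,y)\in A_{i-1}$$
to the next layer. If $i<k$, its other endpoint is the tuple in $A_i$ obtained by overwriting the first $h_i$ entries of $x$ with $w$. If $i=k$, its other endpoint is $w\in C$. Define *right edges* in the same way on the primed layers.

Two facts about these edges will be used:

- An edge of level $i$ preserves the first $h_{i-1}$ entries.
- If $i<k$, it also preserves all entries after position $h_i$.

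Let $Q$ contain the pairs $(u,v)\in A_0\times A_0'$ whose $2t$ entries form a clique. Each level has $O(N^{t+2^{i-1}})$ edges and $2^{k-1}\le t$, so the size and time bounds hold.

**Completeness.** Write a $(2t+1)$-clique as $z,u_1,\dots,u_t,v_1,\dots,v_t$. Consider the sequence $z,u_1,v_1,u_2,v_2,\dots$. Its prefix of length $h_i=2h_{i-1}+1$ consists of $z$ and the first $h_{i-1}$ entries of each of $u$ and $v$. It therefore forms a clique together with $(u_{h_{i-1}+1},\dots,u_t)$, and likewise for $v$.

Using this prefix as $w$ at level $i$ gives paths of length $k$ from $u$ and from $v$ to the same vertex of $C$. Also $(u,v)\in Q$.

**Soundness.** Suppose a path of length less than $4k$ joins a pair $(u,v)\in Q$. It uses an odd number of left edges and an odd number of right edges of each level. If every level contributed at least four edges, the length would be at least $4k$. So for some $i$, the path uses exactly one left edge and exactly one right edge of level $i$.

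Before this left edge, the path uses only levels below $i$, which preserve all entries after position $h_{i-1}$. So the left edge is defined by $y=(u_{h_{i-1}+1},\dots,u_t)$ and some $w$. Symmetrically, the right edge is defined by $y'=(v_{h_{i-1}+1},\dots,v_t)$ and some $w'$.

Between the two edges, the path uses only levels above $i$, which preserve the first $h_i$ entries. Hence $w=w'$.

The two edges show that $(w,y)$ and $(w,y')$ form cliques. Membership in $Q$ shows that $(y,y')$ forms a clique. Together they give a clique of size $h_i+2(t-h_{i-1})=2t+1$. ∎

*Proof of Theorem 1.4.* Choose $k>\beta/(2\epsilon)$ and $t\ge\max\{2^k-1,\,2^{k-1}/c\}$. The graph of Theorem 5.1 has $n=\Theta(N^t)$ vertices and $O(n^{1+c})$ edges. Since $(2-\epsilon)2k+\beta<4k$, a $(2-\epsilon,\beta)$-approximation distinguishes its two cases.

Put $\gamma=1/(2t)$. A combinatorial algorithm with running time $O(n^{2+\gamma})$ would detect $(2t+1)$-cliques combinatorially in $O(N^{2t+1/2})$ time, contrary to the hypothesis. ∎
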